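# Ritt's decomposition theorems for entire functions of finite order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend both of Ritt's theorems on compositions of polynomials to entire functions of finite order. Any two factorizations of such a function into primes have the same length and are connected by Ritt moves, and all its double decompositions reduce to seven families. The same holds, with no restriction on growth, for entire functions whose sublevel sets have bounded components.

The proof replaces transcendental functions by polynomials through conformal welding, and then shows that certain branches of a covering correspondence generate a finite group.

## 1. Introduction

In 1922, Ritt determined how far a polynomial is from having a unique factorization under composition [Ri]. His first theorem says that any two factorizations into primes have the same length and differ by a sequence of exchanges of adjacent factors. His second theorem describes these exchanges: they come from powers and from the Chebyshev polynomials $T_n$, defined by $T_n(\cos s)=\cos ns$.

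Factorization of transcendental entire functions has been studied since the 1950s; see the books [Gr, CY]. Many functions are known to be prime, and uniqueness of factorization has been proved for compositions of various special forms, for instance in [Ur, NY]. It is natural to ask whether Ritt's theorems themselves extend to entire functions. The absence of such results is pointed out in the introduction of [Pa], where the equation

$$f_1\circ g_1=f_2\circ g_2 \tag{1.1}$$

is solved for polynomials $f_1,f_2$ and entire $g_1,g_2$.

In this paper, we prove both theorems for all entire functions of finite order. In particular, all four functions in (1.1) may be transcendental.

### 1.1. Factorizations and Ritt moves

Functions that are composed are always non-constant, and we set $\deg f=\infty$ if $f$ is transcendental. If $F=f\circ g$ with $f,g$ entire, then $f$ is a *left factor* and $g$ is a *right factor* of $F$. An entire function $p$ with $\deg p\ge2$ is *prime* if, whenever $p=a\circ b$ with $a$ meromorphic in $\mathbb C$ and $b$ entire, one of $a,b$ has degree one.

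A *prime factorization* of $F$ is an expression $F=p_1\circ\dots\circ p_m$ with prime entire $p_j$. It need not exist, as $e^z$ shows. We identify factorizations that differ by inserting $\ell^{-1}\circ\ell$ between adjacent factors, with $\ell$ affine.

Ritt's two identities have transcendental versions. The first is

$$\big(z^rh(z)^n\big)\circ z^n=z^n\circ\big(z^rh(z^n)\big), \tag{1.2}$$

where $h$ is entire, $r\ge0$ and $\gcd(r,n)=1$. The second is

$$u\circ T_n=T_n\circ v,\qquad u(\cos s)=\cos\big(ks+nA(s)\big),\quad v(\cos s)=\cos\big(ks+A(ns)\big), \tag{1.3}$$

where $A$ is an odd $2\pi$-periodic entire function and $\gcd(k,n)=1$. In (1.3), each of $u^2-1$ and $v^2-1$ has exactly two zeros of odd multiplicity, namely $\pm1$.

A *Ritt move* in a prime factorization replaces two adjacent factors forming one side of (1.2) or (1.3) by the other side. All four factors must be prime, and the identity may be pre- and post-composed with affine maps. A Ritt move interchanges two adjacent degrees.

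### 1.2. Statement of the main result

To *normalize* a solution of (1.1) means to interchange the indices if necessary, and to replace each pair $(f_i,g_i)$ by $(f_i\circ\ell_i^{-1},\ell_i\circ g_i)$ with $\ell_i$ affine. Theorems 5.1 and 6.1 give more precise and more general versions of the following result.

**Main Theorem.** *Let $F$ be an entire function of finite order.*

1. *Any two prime factorizations of $F$ are connected by finitely many Ritt moves. In particular, they have the same length and the same degrees up to order. If the degrees occur in the same order, the factorizations coincide.*
2. *If $F=f_1\circ g_1=f_2\circ g_2$ with entire $f_i,g_i$, then after normalization there are entire functions $U,u_i,v_i,w$ such that*
$$f_i=U\circ u_i,\qquad g_i=v_i\circ w,\qquad u_1\circ v_1=u_2\circ v_2,$$
*and the last identity belongs to one of the seven families of Theorem 5.1. In particular, $u_2$ is one of $z^n$, $T_n$, $3z^4-4z^3$ and $\cos\sqrt z$.*

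For example, if a composition of transcendental primes has finite order, then it has no other prime factorization.

**Remark 1.1.** We do not treat all entire functions of infinite order. Some hypothesis is needed in part (2), since the identity $e^z\circ(z+e^z)=(ze^z)\circ e^z$ does not reduce to our list. See Question 6.5.

### 1.3. Connections with earlier work

Two cases of (1.1) were understood before. If both $f_i$ are polynomials, Pakovich [Pa] reduced the equation to the Bilu–Tichy classification [BT]. If both $g_i$ are polynomials, it was solved by Flatto [Fl] for equal degrees and by Lysenko [Ly] in general. We include a proof in the latter case, because we need the answer in a particular form. Recently, Ma, Wang and Yao [MWY] solved (1.1) when $f_1=f_2$ is periodic.

The use of the curve $f_1(x)=f_2(y)$ to find common right factors goes back to Eremenko–Rubel [ER] and Ng [Ng]. Ng and Wang [NW] transferred Ritt's theory to finite Blaschke products by comparing them with polynomials, and our welding step is a version of that comparison. Here it gives different polynomials at different scales, so the work lies in recovering a global identity from them.

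The first theorem meets a further obstacle with no polynomial counterpart. Exchanging a quadratic polynomial with a periodic prime can produce the factor $\cos\sqrt z$, which has no prime factorization.

### 1.4. Organization of the paper

Section 2 introduces the classes of entire functions and the curves attached to (1.1). Section 3 collects facts about polynomials. In Section 4, we find the common left factor $U$. Section 5 lists the resulting solutions, and Section 6 treats prime factorizations.

## 2. Locally proper entire functions

In this section, we isolate the consequence of finite order that the proofs use.

### 2.1. Admissible solutions

**Definition 2.1** (The class $\mathscr F$). An entire function $f$ is *locally proper* if, for every $M>0$, all components of $\{|f|<M\}$ are bounded. The class $\mathscr F$ consists of the entire functions that are locally proper or have finite lower order.

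Polynomials are locally proper. So are functions of lower order less than $1/2$, because their minimum modulus is unbounded [Kj].

**Definition 2.2** (Admissibility). A solution of (1.1) is *admissible* if, after possibly interchanging the indices, one of the following holds:

- **(A1)** $f_1$ and $f_2$ are locally proper;
- **(A2)** $f_2$ is locally proper, $g_1$ is a polynomial and $g_2$ is transcendental; or $f_2$ is a polynomial and $f_1$ is transcendental;
- **(A3)** $g_1$ and $g_2$ are polynomials.

**Lemma 2.3.** *If $F\in\mathscr F$, then every left factor of $F$ lies in $\mathscr F$, and every solution $F=f_1\circ g_1=f_2\circ g_2$ is admissible.*

*Proof.* Suppose that $F=f\circ g$ is locally proper, and let $D$ be a component of $\{|f|<M\}$. A component of $g^{-1}(D)$ is a component of $\{|F|<M\}$. It is bounded, so $g$ maps it properly onto $D$, and $D$ is bounded. Thus all left factors are locally proper, and (A1) holds.

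Suppose that $F=f\circ g$ has finite lower order, and write $\mathcal M$ for the maximum modulus. Pólya's inequality [Po] gives $c>0$ such that
$$\mathcal M(r,F)\ge \mathcal M\big(c\,\mathcal M(r/2,g),f\big)$$
for large $r$. Hence $f$ has finite lower order, and it has lower order zero if $g$ is transcendental. So (A1), (A2) or (A3) holds according as two, one or none of the $g_i$ are transcendental. ∎

### 2.2. Curves and covering correspondences

For entire $f_1,\dots,f_s$, the set $\{f_1(y_1)=\dots=f_s(y_s)\}\subset\mathbb C^s$ is an analytic curve. By a *component* of this curve we mean the normalization of an irreducible component. The coordinates are non-constant holomorphic functions on it, and its map to $\mathbb C^s$ is proper and injective off a countable set. A non-constant holomorphic map from a connected Riemann surface to the curve lifts to one of the components. The curve $f(y_1)=f(y_2)$ is the *covering correspondence* of $f$.

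A solution of (1.1) therefore determines a component $C$ of $f_1(x)=f_2(y)$ and a holomorphic map $w\colon\mathbb C\to C$ with
$$g_1=x\circ w,\qquad g_2=y\circ w.$$
We call $C$ the *curve of the solution*. It is neither compact nor hyperbolic, so it is isomorphic to $\mathbb C$ or $\mathbb C^*$.

From now on, levels $M$ are large and differ from the moduli of the critical values of the $f_i$. If $f$ is locally proper, let $D_f(M)$ be the component of $\{|f|<M\}$ containing $0$. These sets are Jordan domains with analytic boundary, and they exhaust $\mathbb C$.

On a component $E$ with a base point, let $E(M)$ be the component of $\{|f_1(y_1)|<M\}$ containing that point. These sets exhaust $E$. If all $f_k$ are locally proper, then $E(M)$ is relatively compact and is bounded by finitely many analytic circles, and each map $y_k\colon E(M)\to D_{f_k}(M)$ is proper. By the maximum principle, $E\setminus E(M)$ has no compact component. In particular, $E(M)$ is a disc if $E\cong\mathbb C$, and an annulus if $E\cong\mathbb C^*$.

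**Lemma 2.4** (Boundary circles). *Let $f$ be locally proper, and let $E$ be a component of $f(y_1)=\dots=f(y_s)$.*

1. *Each $y_k$ maps every boundary circle of $E(M)$ homeomorphically onto $\partial D_f(M)$. Hence its degree on $E(M)$ equals the number of these circles.*
2. *If $E=\mathbb C$, then each $y_k$ is affine. If $E=\mathbb C^*$, then each $y_k$ has the form $\alpha t+\beta+\gamma/t$ with $\alpha\gamma\ne0$.*

*Proof.* Choose a coordinate $\zeta$ near $\partial D_f(M)$ in which $f=M\zeta^d$. On a boundary circle of $E(M)$, each ratio $\zeta(y_j)/\zeta(y_k)$ is a constant root of unity. So $y_k$ determines the other coordinates there. The analytic curve is smooth over $|f|=M$, and hence $y_k$ is injective on the circle. This proves (1).

In the situation of (2), it follows that $y_k$ is a rational function of degree one or two, respectively, with a pole at each end of $E$. ∎

## 3. Polynomials and their deck groups

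This section contains known material, stated in the form we need.

### 3.1. The theorems of Ritt and Bilu–Tichy

The degree of a Laurent polynomial means its degree as a rational map. Polynomials count as Laurent polynomials.

**Theorem 3.1** (Bilu–Tichy; [BT, Theorem 9.3], [Pa, Theorem 3.1]). *Let $P_1\circ L_1=P_2\circ L_2$, with polynomials $P_i$ and Laurent polynomials $L_i$. After normalization, there are polynomials $V,A_1,A_2$ with $P_i=V\circ A_i$ and $A_1\circ L_1=A_2\circ L_2$, such that one of the following holds:*

- *(a) $A_2=z^n$ or $A_2=T_n$;*
- *(b) $A_1=(z^2-1)^3$ and $A_2=3z^4-4z^3$. Moreover, $L_i=\tilde L_i\circ W$ with $W$ rational, where $\tilde L_1,\tilde L_2$ are Laurent polynomials of degrees $4$ and $6$ with poles at both $0$ and $\infty$.*

**Theorem 3.2** (Ritt [Ri]). *Let $A_1\circ w_1=A_2\circ w_2$ be an identity of polynomials in which $\deg A_1=\deg w_2$ and $\deg A_2=\deg w_1$ are coprime. After normalization, and after post-composing both sides with one affine map, $(A_1,A_2)$ is $(z^rh(z)^n,z^n)$ with $h$ a polynomial, or $(T_d,T_n)$.*

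### 3.2. Germs at infinity

Groups of germs enter the study of (1.1) as in [Ly]. The *multiplier* of a conformal germ $\gamma$ fixing $\infty$ is $\lim_{z\to\infty}\gamma(z)/z$. The multiplier is injective on every torsion group of germs, so finite groups of germs are cyclic.

For a polynomial $p$, let $\Gamma_p$ be the group of germs with $p\circ\gamma=p$. It has order $\deg p$, and its orbits near $\infty$ are the fibers of $p$. Hence an entire function is $\Gamma_p$-invariant exactly when it has $p$ as a right factor.

**Lemma 3.3** (Finite groups). *If $K=\langle\Gamma_p,\Gamma_q\rangle$ is finite, then $K=\Gamma_P$ for a polynomial $P$.*

*Proof.* Every $\gamma\in K$ is a composition of branches of $p^{-1}\circ p$ and $q^{-1}\circ q$. So it is an algebraic function, integral over $\mathbb C[z]$, and all its branches at $\infty$ lie in $K$. Therefore $P=\prod_{\gamma\in K}\gamma$ is a polynomial. It is $K$-invariant and has degree $|K|$. ∎

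**Lemma 3.4** (Parabolic symmetries). *The group of germs with multiplier $1$ that preserve a non-constant entire function $\Phi$ is trivial or infinite cyclic.*

*Proof.* Among its non-trivial elements, choose $\tau(z)=z+az^{1-j}+\cdots$, with $a\ne0$ and $j\ge1$ least. Let $\Xi$ be an attracting Fatou coordinate, mapping a petal onto a right half-plane. Thus $\Xi\circ\tau=\Xi+1$ and $\Xi'(z)\sim z^{j-1}/a$. The function $\Psi=\Phi\circ\Xi^{-1}$ has period $1$, so it extends to an entire function.

Let $\chi(z)=z+bz^{1-j}+\cdots$ be any element of the group. The maps
$$\chi_k(\zeta)=\Xi\circ\chi\circ\Xi^{-1}(\zeta+k)-k$$
preserve $\Psi$ and converge locally uniformly to $\zeta+b/a$ as $k\to\infty$. Hence $b/a$ is a period of $\Psi$. If $b=0$, local injectivity of $\Psi$ at a non-critical point gives $\chi_k=\mathrm{id}$ for large $k$, so $\chi=\mathrm{id}$. Thus $\chi\mapsto b/a$ embeds our group in the group of periods of $\Psi$, which is infinite cyclic. ∎

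## 4. Common left factors

We now show that, apart from a common left factor, one of the outer functions in an admissible solution is of a very special kind.

**Theorem 4.1** (Reduction). *For an admissible solution with curve $C$, after normalization there are entire functions $U,u_1,u_2$ with $f_i=U\circ u_i$ and $u_1(x)=u_2(y)$ on $C$, such that one of the following holds:*

- *(a) $u_2=z^n$ or $u_2=T_n$;*
- *(b) $u_1=(z^2-1)^3$, $u_2=3z^4-4z^3$, and $x,y$ are Laurent polynomials on $C=\mathbb C^*$;*
- *(c) $u_2=\cos\sqrt z$, and $x=t^2$, $y=(\pi+B(t))^2$ on $C=\mathbb C$, where $B$ is an odd polynomial.*

If $x,y$ are Laurent polynomials, it suffices to find any such $U,u_1,u_2$ with $u_1,u_2$ polynomials. Theorem 3.1 then gives (a) or (b).

### 4.1. Conjugates and finite groups

Assume that $f_2$ is locally proper. On a component of the $x$-preimage of a disc, $f_2(y)$ is bounded, and hence so is $y$. Such a component is therefore a finite branched cover of the disc. In particular, $x\colon C\to\mathbb C$ is onto, and paths avoiding its countably many critical values lift to $C$.

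Fix a non-critical value $x_0$. The germs $y\circ x^{-1}$ at $x_0$ are called the *conjugates* of $y$. Each conjugate $\eta$ satisfies $f_2\circ\eta=f_1$. Any two conjugates are related by continuation along a loop that avoids the critical values.

A finite set $S=\{\eta_1,\dots,\eta_s\}$ of conjugates determines a component $E_S$ of $f_2(y_1)=\dots=f_2(y_s)$. It also determines a germ $t\colon(\mathbb C,x_0)\to E_S$ with $\eta_k=y_k\circ t$. We use $t(x_0)$ as the base point.

**Proposition 4.2.** *If $f_2$ is locally proper and every $E_S$ is isomorphic to $\mathbb C$ or $\mathbb C^*$, then conclusion (a) of Theorem 4.1 holds.*

*Proof.* We first find $q\in\{z^n,T_n\}$ and an affine $\ell$ such that $f_2=U\circ q\circ\ell$ and the germ $q\circ\ell\circ\eta$ is the same for all conjugates $\eta$.

Suppose that every $E_S$ is $\mathbb C$. By Lemma 2.4, any two conjugates differ by an element of the group $\Lambda$ of affine maps preserving $f_2$. A periodic function is bounded on a line, so $\Lambda$ contains no non-trivial translation. Hence $\Lambda$ is abelian and fixes a point, which we move to $0$ by a translation $\ell$. The Taylor series of $f_2$ shows that $\Lambda$ is a rotation group of some finite order $n$. We take $q=z^n$.

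Now suppose that $E=E_S=\mathbb C^*$ for some $S$, and let $\eta$ be any conjugate. By Lemma 2.4, the proper map $y_1$ has degree two on $E$ and degree at most two on $E_{S\cup\{\eta\}}$. So the projection $E_{S\cup\{\eta\}}\to E$ is an isomorphism. Thus $\eta=Y_\eta\circ t$, where $Y_\eta\colon E\to\mathbb C$ is proper of degree two, and $\Phi=f_2\circ Y_\eta$ does not depend on $\eta$.

Continue the elements of $S$ along a loop that takes $\eta_1$ to $\eta$. We obtain conjugates $\eta_1'=\eta,\eta_2',\dots,\eta_s'$, which determine the same component $E$. Hence $(Y_{\eta_1'},\dots,Y_{\eta_s'})$ lifts to a holomorphic map $\gamma\colon E\to E$ with $y_1\circ\gamma=Y_\eta$. Comparing degrees, we see that $\gamma$ is an automorphism. It preserves $\Phi$.

Choose $\ell$ and the coordinate $\zeta$ on $\mathbb C^*$ so that $\ell\circ y_1=(\zeta+\zeta^{-1})/2$. By the Laurent series of $\Phi$, the automorphisms preserving $\Phi$ are the maps $\omega\zeta^{\pm1}$ with $\omega^n=1$, for some $n$. Therefore $\Phi$ is an entire function of
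$$(\zeta^n+\zeta^{-n})/2=T_n\circ\ell\circ y_1,$$
and every $\gamma$ preserves this expression. We take $q=T_n$.

In both cases, the common germ $q\circ\ell\circ\eta$ extends to an entire function $u_1$. Indeed, over any disc containing $x_0$, it is given by averaging $q\circ\ell\circ y$ over the sheets of one component of the preimage. Then $u_1(x)=q(\ell(y))$ on $C$, and so $f_1=U\circ u_1$. ∎

### 4.2. Proof of Theorem 4.1: case (A1)

Fix a large level $M$, and consider the proper maps
$$f_1\ \text{on}\ D_{f_1}(M),\qquad f_2\ \text{on}\ D_{f_2}(M),\qquad f_1(x)=f_2(y)\ \text{on}\ C(M).$$
Near each boundary circle, the relevant map is $M\zeta^d$ in a coordinate $\zeta$ that identifies the circle with $\{|\zeta|=1\}$. Weld the disc $\{|\zeta|\ge1\}\cup\{\infty\}$ to the circle, and extend the map by the same formula.

Each of the three planar domains becomes a Riemann sphere, and its map acquires one pole for each boundary circle. In these coordinates, $x$ and $y$ are monomials near $\partial C(M)$, so they extend to the welded spheres too. Recall that $C(M)$ has at most two boundary circles, and place the poles at $\infty$, or at $0$ and $\infty$. We obtain an identity
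$$P_1\circ L_1=P_2\circ L_2$$
with polynomials $P_i$ and Laurent polynomials $L_i$. We also obtain conformal embeddings $\iota_i$ of $D_{f_i}(M)$ and $\iota$ of $C(M)$ such that
$$P_i\circ\iota_i=f_i,\qquad L_1\circ\iota=\iota_1\circ x,\qquad L_2\circ\iota=\iota_2\circ y.$$

Theorem 3.1 gives polynomials $A_1,A_2$, depending on $M$, with
$$A_1\circ\iota_1\circ x=A_2\circ\iota_2\circ y\quad\text{on } C(M). \tag{4.1}$$
We absorb the affine normalizations into the $\iota_i$.

**Alternative (a) of Theorem 3.1 occurs for arbitrarily large $M$.** After interchanging the indices, $A_2$ is a power or a Chebyshev polynomial along a sequence $M\to\infty$. Fix a finite set $S$ of conjugates. For large $M$ in this sequence, the corresponding points of $x^{-1}(x_0)$ lie in $C(M)$. By (4.1), the functions $A_2\circ\iota_2\circ y_k$ coincide on $E_S(M)$.

Hence $E_S(M)$ maps holomorphically to a component $\widehat E$ of $A_2(y_1)=\dots=A_2(y_s)$. This map is open and injective off a countable set, so it is an embedding. The component $\widehat E$ is parametrized by
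$$y_k=\omega_k\zeta\qquad\text{or}\qquad y_k=\tfrac12\big(\omega_k\zeta+(\omega_k\zeta)^{-1}\big),$$
with roots of unity $\omega_k$. It is therefore planar, and $y_1$ has degree at most two on it.

So the degree of $y_1\colon E_S(M)\to D_{f_2}(M)$, which is non-decreasing in $M$, is eventually one or two. If it is one, then $E_S\cong\mathbb C$. If it is two, then $E_S(M)$ is an annulus by Lemma 2.4, and $y_1$ has exactly two critical points on it. In that case $E_S$ is a double cover of $\mathbb C$ branched over two points, so $E_S\cong\mathbb C^*$. Proposition 4.2 applies.

**Alternative (b) of Theorem 3.1 occurs for all large $M$.** Since $(x,y)$ is generically injective, the map $W$ in that alternative has degree one. So the degrees of $x$ and $y$ on $C(M)$ are $\deg A_2$ and $\deg A_1$, which are $4$ and $6$ in some order. These degrees are non-decreasing in $M$, and hence constant. It follows that $x$ and $y$ are proper maps on $C$, given by Laurent polynomials.

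For generic $\xi$, the set $N(\xi)=y(x^{-1}(\xi))$ has $\deg A_2$ elements. By (4.1), it is a full fiber of $A_2\circ\iota_2$ for all large $M$. Any two such sets are therefore equal or disjoint.

Let $u_1(\xi)$ be the product of the elements of $N(\xi)$. This defines a polynomial, and counting its zeros gives $\deg u_1=\deg y$. The function $u_1(x)$ is constant on the generic fibers of $y$. Hence $u_1(x)=u_2(y)$ for a polynomial $u_2$ of degree $\deg x$. The generic fibers of $u_2$ are then exactly the sets $N(\xi)$, on which $f_2$ is constant. Thus $f_2=U\circ u_2$ and $f_1=U\circ u_1$ for an entire $U$, which suffices. ∎

### 4.3. Proof of Theorem 4.1: case (A2)

We use the Picard theorem for Riemann surfaces, in the form given in [Ro]: *a holomorphic map from a punctured disc to a hyperbolic Riemann surface $E$ extends across the puncture, with values in $E$ or in a Riemann surface containing $E$.*

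Under either condition in (A2), $f_2$ is locally proper, the map $x\colon C\to\mathbb C$ is proper and hence rational, and $y$ is not rational. By Proposition 4.2, it is enough to show that no $E=E_S$ is hyperbolic.

Let $\Sigma$ be the compact Riemann surface on which all branches of $x^{-1}$ are single-valued. The conjugates define a holomorphic map to $E$ from the complement of a finite set in $\Sigma$. Its first coordinate is the composition of $y$ with a finite map from $\Sigma$ onto the sphere. So this coordinate has an essential singularity at one of the punctures.

Suppose that $E$ is hyperbolic. Then the map extends across this puncture, and its value $e$ there cannot lie in $E$. Thus $e$ is a puncture of $E$ at which $y_1$ has an essential singularity.

Let $\Delta$ be a closed coordinate disc about $e$. For large $M$, the relatively compact domain $E(M)$ contains $\partial\Delta$. Its boundary circles inside $\Delta$ bound disjoint discs in $\Delta\setminus E(M)$, and each of these discs contains $e$ by the maximum principle. So there is exactly one such circle, and it shrinks to $e$ as $M\to\infty$.

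By Lemma 2.4, $y_1$ maps this circle homeomorphically onto a Jordan curve. The argument principle now shows that $y_1$ takes each value outside $y_1(\partial\Delta)$ only finitely often in $\Delta\setminus\{e\}$. This is impossible at an essential singularity. ∎

### 4.4. Proof of Theorem 4.1: case (A3)

Here $C=\mathbb C$, and $x,y$ are polynomials. Write $\Gamma_x=\langle\sigma_1\rangle$ and $\Gamma_y=\langle\sigma_2\rangle$. These groups intersect trivially because $(x,y)$ is generically injective. The group $\Gamma=\langle\sigma_1,\sigma_2\rangle$ preserves $\Phi=f_1\circ x=f_2\circ y$.

If $\Gamma$ is finite, Lemma 3.3 gives a polynomial $P=u_1\circ x=u_2\circ y$ with $\Phi=U\circ P$, which suffices. So assume that $\Gamma$ is infinite.

**Claim I.** *The $\sigma_i$ have even order, the group $K=\langle\sigma_1^2,\sigma_2^2\rangle$ is finite and central, and $\Gamma/K$ is infinite dihedral.*

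The multipliers of $\Gamma$ form a finite cyclic group. By Lemma 3.4, the kernel of the multiplier is an infinite cyclic group $\langle\tau\rangle$. The centralizer $\Gamma^+$ of $\tau$ has index at most two. It is abelian, since its quotient by the central subgroup $\langle\tau\rangle$ is cyclic. Its torsion subgroup $K^+$ is finite and normal in $\Gamma$. In fact $K^+$ is central, because conjugation preserves multipliers.

If some $\sigma_i$ lay in $\Gamma^+$, it would lie in $K^+$, and $\Gamma$ would be finite. So both $\sigma_i$ lie outside $\Gamma^+$. They have even order, and $K\subset K^+$. The infinite group $\Gamma/K$ is generated by two involutions, which proves the claim.

**Claim II.** *There are polynomials $w_i$ with $\Gamma_{w_i}=\langle\sigma_i^2\rangle$.*

The coefficients in $X$ of
$$R(X,z)=\prod_{\delta\in\Gamma_y}\big(X-x(\delta(z))\big)$$
are polynomials in $z$. They are invariant under $\sigma_1^2$, which is central and preserves $x$. If they were all invariant under $\sigma_1$, we would have $x\circ\sigma_2\circ\sigma_1=x\circ\delta$ for some $\delta\in\Gamma_y$. Then $\sigma_2\sigma_1\in\Gamma_x\Gamma_y$, which is false in $\Gamma/K$.

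By Lüroth's theorem, the field generated by $x$ and these coefficients is generated by one polynomial $w_1$. It has the required property. The same argument gives $w_2$, proving the claim.

By Lemma 3.3, $K=\Gamma_P$ for a polynomial $P=A_1\circ w_1=A_2\circ w_2$. The cyclic group $K$ is generated by two subgroups with trivial intersection. Hence $\deg A_1=\deg w_2$ and $\deg A_2=\deg w_1$, and these numbers are coprime.

The polynomials $x$ and $y$ are quadratic in $w_1$ and $w_2$, respectively. After adding constants to the $w_i$, we therefore have $w_i\circ\sigma_i=-w_i$. By Lemma 3.3 again, the group $\langle K,\sigma_i\rangle$ of order $2|K|$ equals $\Gamma_{Q_i\circ P}$ for a quadratic $Q_i$. So $P\circ\sigma_i=2c_i-P$ for a constant $c_i$, and $A_i-c_i$ is odd. Since $\sigma_1\sigma_2\notin K$, we have $c_1\ne c_2$.

**Claim III.** *One of $A_1,A_2$ is affine.*

Otherwise both degrees are at least three, and we apply Theorem 3.2. In the Chebyshev case, $A_1$ and $A_2$ have the same two critical values. Their midpoint is both $c_1$ and $c_2$, a contradiction.

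In the power case, say $A_2$ has degree $n$ and a single critical value, which must be $c_2$. Put $d=\deg A_1$. Then $c_2$ has at most $1+(d-1)/n$ distinct preimages under $A_1$. By symmetry, so does the different value $2c_1-c_2$. Hence $A_1'$ has at least $2(d-1)(1-1/n)>d-1$ zeros. This contradiction proves the claim.

After interchanging the indices, $A_2$ is affine, and so $t=w_1$ is a coordinate on $C$. Put
$$s=\frac{\pi(P-c_2)}{c_1-c_2}=\pi+B(t),$$
where $B$ is an odd polynomial. After normalization, $x=t^2$ and $y=s^2$. The function $\Phi$ is an entire function of $s$, invariant under $s\mapsto-s$ and $s\mapsto2\pi-s$. Thus $\Phi=U(\cos s)$ for an entire $U$. Conclusion (c) holds with $u_1=-\cos B(\sqrt z)$. ∎

## 5. Description of the double decompositions

It remains to determine which functions $u_1$ can accompany a power or a Chebyshev polynomial. This is a Riemann–Hurwitz computation.

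**Theorem 5.1** (Ritt's second theorem). *Consider an admissible solution of (1.1), for example one whose common value lies in $\mathscr F$. After normalization, there are entire functions $U,u_i,v_i,w$ with*
$$f_i=U\circ u_i,\qquad g_i=v_i\circ w,\qquad u_1\circ v_1=u_2\circ v_2,$$
*and the last identity has one of the following types.*

- ***(I)** The identity (1.2), with $v_1=u_2=z^n$. The case $n=1$ gives the trivial solutions.*
- ***(II)** The identity (1.3), with $v_1=u_2=T_n$ and $n\ge3$.*
- ***(III)** $u_1=(1-z^2)h(z)^2$, $v_1=\cos z$, $u_2=z^2$ and $v_2=h(\cos z)\sin z$, with $h$ entire.*
- ***(IV)** $u_2=T_n$ and $v_2=\cos(\pi l/n+B(z))$, with $l\in\mathbb Z$ and $B$ odd and entire. Either $v_1=z^2$, or $v_1=\cos z$ and $B(z+2\pi)=B(z)+2\pi k/n$ for some $k\in\mathbb Z$.*
- ***(V)** $u_2=T_n$ with $n\in\{3,4\}$, the function $u_1^2-1$ has exactly three zeros of odd multiplicity, and $v_1=L(e^z)$ for a Laurent polynomial $L$ of degree $n$.*
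- ***(VI)** $u_1=(z^2-1)^3$, $u_2=3z^4-4z^3$, and $v_1,v_2$ are Laurent polynomials in $e^z$.*
- ***(VII)** $u_1=-\cos B(\sqrt z)$, $v_1=z^2$, $u_2=\cos\sqrt z$ and $v_2=(\pi+B(z))^2$, with $B$ an odd polynomial.*

*Proof.* We take $v_1,v_2$ to be the lifts of $x,y$ to the universal cover $\mathbb C$ of $C$, and we lift $w$ as well. Conclusions (b) and (c) of Theorem 4.1 give (VI) and (VII).

Assume that conclusion (a) holds, and choose such a representation with $n$ least. Since $T_1=z$ and $T_2=2z^2-1$, we may assume $n\ge3$ in the Chebyshev case. The map $x\colon C\to\mathbb C$ is proper, and its degree $m$ is the number of conjugates of $y$. Its total ramification is
$$m-\chi(C)\le m. \tag{5.1}$$

**The power case.** The monodromy of $y=u_1^{1/n}$ is the group of $m$-th roots of unity, and $m$ divides $n$. So $y^m$ is an entire function of $x$, and $m=n$ by minimality. If $n=1$, we have (I).

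Let $n\ge2$. A zero of $u_1$ of multiplicity $r\not\equiv0\pmod n$ contributes $n-\gcd(r,n)\ge n/2$ to (5.1). So there are one or two such zeros. If there is one, then $\gcd(r,n)=1$, and moving it to $0$ gives (I). If there are two, then both local monodromies are $y\mapsto-y$. Hence $n=2$, and moving the zeros to $\pm1$ gives (III).

**The Chebyshev case.** Locally, write $y=\cos H$ and $u_1(x)=\cos nH$. As a multivalued function of $x$, $H$ is branched exactly at the zeros of odd multiplicity of $u_1^2-1$. Let $b$ be their number. The local monodromy at each of them is a reflection $H\mapsto2\alpha-H$ with $\alpha\in\frac\pi n\mathbb Z$.

Modulo $2\pi$, the monodromy group $\Lambda$ is thus a subgroup of the dihedral group $D_n=\{H\mapsto\pm H+2\pi j/n\}$, generated by these reflections. The stabilizer of $y$ in $\Lambda$ is $\Lambda\cap\{\pm1\}$. We have $b\ge1$, since otherwise $y$ is a function of $x$, contrary to minimality.

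If $-1\notin\Lambda$, then $x$ is a Galois cover and each branch point contributes $m/2$ to (5.1). So $b\le2$.

If $-1\in\Lambda$, then $\Lambda=D_m$. Hence $T_m(y)$ is an entire function of $x$, and $m=n$ by minimality. For odd $n$, each branch point contributes $(n-1)/2$. For even $n$, each contributes $n/2-1$ or $n/2$, and both values occur because the reflections generate $D_n$. So (5.1) leaves two possibilities: either $b=2$, or $b=3$ with $n\in\{3,4\}$ and $C=\mathbb C^*$. The latter is (V).

If $b=1$, normalize so that $x=t^2$. Then $H$ is an entire function of $t$, and $H-\alpha$ is odd for some $\alpha\in\frac\pi n\mathbb Z$. This is the first form of (IV).

If $b=2$, move the branch points to $\pm1$ and put $x=\cos s$. Then $H$ is an entire function of $s$. Its reflection symmetries at $s=0$ and $s=\pi$ give
$$H(s)=\alpha+ks/n+A(s),$$
where $\alpha\in\frac\pi n\mathbb Z$, $k\in\mathbb Z$, and $A$ is odd and $2\pi$-periodic. The group $\{s\mapsto\pm s+2\pi j\}$ maps onto $\Lambda$, and $C$ is the quotient of the $s$-plane by the preimage of $\{\pm1\}$.

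If $-1\notin\Lambda$, this preimage consists of translations. So the $s$-plane is the universal cover of $C$, and we obtain the second form of (IV).

If $-1\in\Lambda$, then $\Lambda=D_n$ forces $\gcd(k,n)=1$. After translating $s$ by a multiple of $\pi$ and changing the signs of $x$ and $y$ if necessary, we have $\alpha=0$. The preimage is then $\{s\mapsto\pm s+2\pi nj\}$. So $z=\cos(s/n)$ is a coordinate on $C$, and we obtain (II). ∎

**Remark 5.2.** In type (V), $u_1$ must be transcendental, because $u_1^2-1$ has even degree for a polynomial $u_1$.

## 6. Prime factorizations

In this section, we deduce the first part of the Main Theorem for the whole class $\mathscr F$.

**Theorem 6.1** (Ritt's first theorem). *Any two prime factorizations of a function $F\in\mathscr F$ are connected by finitely many Ritt moves. A prime factorization of $F$ is determined by its ordered sequence of degrees.*

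We use two elementary facts; for the second, compare [Gr].

- **(P1)** A function $R(e^\beta)$, with $R$ rational and $\beta$ entire, has order at least one. It is not prime, since it equals $R(z^2)\circ e^{\beta/2}$. In types (III)–(VI), one of $g_1,g_2$ has this form.
- **(P2)** A non-periodic entire function $u$ with $\deg u\ge2$ is prime if it is not a composition of two entire functions of degree at least two. Indeed, suppose that $u=a\circ b$ and $a$ has a pole $c\in\mathbb C$. Then $b=c+e^\beta$ and $u=a(c+e^z)\circ\beta$. So $\beta$ is affine and $u$ is periodic, a contradiction.

### 6.1. The factor $\cos\sqrt z$

**Lemma 6.2.** *If $f\in\mathscr F$ has a prime factorization, then it has no right factor of the form $\cos\sqrt{\ell(z)}$ with $\ell$ affine.*

*Proof.* Suppose otherwise. After an affine change of variable, $c=\cos\sqrt z$ and a prime $p$ are both right factors of $f$. Apply Theorem 5.1 with $\{g_1,g_2\}=\{c,p\}$. Since $c$ has order $1/2$, (P1) excludes types (III)–(VI). Up to an affine map, $p=v_i\circ w$, so $v_i$ or $w$ is affine.

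Suppose that $v_i$ is affine, so that $p$ is a right factor of $c$. There are uncountably many pairs $t'\ne\pm t$ with $p(t'^2)=p(t^2)$. Each satisfies $t'=\pm t+2\pi j$ for some integer $j\ne0$. By the identity theorem, $p(t^2)$ has a period $2\pi j$. As this function is even, there is an entire $a$ with
$$p=a\circ\cos(\sqrt z/j)=(a\circ T_2)\circ\cos\big(\sqrt z/(2j)\big).$$
This contradicts primality.

Suppose that $w$ is affine. Type (VII) is impossible because $c$ is transcendental. In types (I) and (II), $v_1$ is a polynomial. So $v_1$ corresponds to $p$, we have $n\ge2$, and $v_2$ equals $c$ up to affine maps on both sides.

In type (I), the critical set of $v_2$ is invariant under a rotation of order $n$. But the critical set of $c$ is an unbounded subset of a ray.

In type (II), the values $\pm1$ of $v_2$ have together exactly two preimages of odd multiplicity. For $c$, the values $\pm1$ have together exactly one such preimage, and every other value has infinitely many. So both types are impossible. ∎

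### 6.2. Exchanging two primes

Two right factors are *equivalent* if they differ by post-composition with an affine map.

**Lemma 6.3.** *Let $F=f\circ p\in\mathscr F$, where $p$ is prime and $f$ is affine or has a prime factorization. Let $q$ be a prime right factor of $F$ that is not equivalent to $p$. Then $\deg p\ne\deg q$. If moreover $\deg q\ne2$, then there is a Ritt move $q'\circ p=p'\circ q$ in which $q'$ is a right factor of $f$ and $\deg q'=\deg q$.*

*Proof.* Note that $f\in\mathscr F$ by Lemma 2.3. Apply Theorem 5.1 with $\{g_1,g_2\}=\{p,q\}$. Types (III)–(VI) are excluded by (P1). The map $w$ is affine, since otherwise both $v_i$ are affine and $p,q$ are equivalent. We may take $w=z$.

In type (VII), primality of $v_2$ makes $B$ linear. Then both $u_1$ and $u_2$ have the form $\pm\cos\sqrt{\ell(z)}$. One of them is a right factor of $f$, contrary to Lemma 6.2.

So we have type (I) or (II), with $n\ge2$. The functions $v_1=u_2$ and $v_2$ are prime, and $\deg u_1=\deg v_2$. If $\deg v_1=\deg v_2$, then $\Gamma_{v_1}$ and $\Gamma_{v_2}$ are subgroups of equal order in the cyclic group $\Gamma_{u_2\circ v_2}$. They coincide, so $p$ and $q$ are equivalent. This contradiction proves the first assertion.

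Now let $\deg q\ne2$. It remains to prove that $u_1$ is prime. In type (I), it has exactly one zero whose multiplicity is not divisible by $n$. In type (II), $u_1^2-1$ has exactly two zeros of odd multiplicity. So $u_1$ is not periodic. By (P2), it suffices to exclude $u_1=a\circ b$ with entire $a,b$ of degree at least two.

Suppose that such $a,b$ exist. Let $C_1$ be the curve of the solution $a\circ(b\circ v_1)=u_2\circ v_2$, and write
$$b\circ v_1=x_1\circ w_1,\qquad v_2=y_1\circ w_1,\qquad w_1\colon\mathbb C\to C_1.$$

If $C_1=\mathbb C$, then $w_1$ or $y_1$ is affine, because $v_2$ is prime. In the first case, $\deg(b\circ v_1)=\deg x_1\le\deg u_2=n$, which is false. In the second case, $u_2=a\circ x_1\circ y_1^{-1}$, so $x_1$ is affine. Then $v_2$ is equivalent to $b\circ v_1$ and is not prime.

Hence $C_1=\mathbb C^*$ and $w_1=e^\beta$. Since $v_2=(y_1\circ\exp)\circ\beta$ is prime, $\beta$ is affine and $v_2$ is periodic. This excludes type (II), where $v_2^2-1$ has exactly two zeros of odd multiplicity.

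In type (I), the function $u_1(z^n)=v_2(z)^n$ is then periodic and invariant under a rotation of order $n$. A non-constant entire function is not doubly periodic, so $n=2$. Thus $u_1(z^2)$ is even and periodic, and $u_1$ has a right factor $\cos\sqrt{\ell(z)}$. Since $\deg q\ne2$, the quadratic $v_1$ corresponds to $p$. So $u_1$ is a right factor of $f$, contrary to Lemma 6.2. ∎

**Proposition 6.4** (Moving a prime to the right). *Let $F=p_1\circ\dots\circ p_m\in\mathscr F$ be a prime factorization, and let $q$ be a prime right factor of $F$ with $\deg q\ne2$. Then finitely many Ritt moves turn this factorization into one that ends with $q$.*

*Proof.* We use induction on $m$. There is nothing to prove if $q$ is equivalent to $p_m$, which is always the case for $m=1$.

Otherwise, Lemma 6.3 gives a Ritt move $q'\circ p_m=p'\circ q$. Here $q'$ is a prime right factor of $p_1\circ\dots\circ p_{m-1}\in\mathscr F$, and $\deg q'\ne2$. By induction, Ritt moves among the first $m-1$ factors bring $q'$ to position $m-1$. One more move finishes the proof. ∎

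### 6.3. Proof of Theorem 6.1

Let $F=p_1\circ\dots\circ p_m=q_1\circ\dots\circ q_k$ be prime factorizations. We use induction on $m+k$. If $m=1$ or $k=1$, then $F$ is prime and the factorizations coincide.

If $p_m$ and $q_k$ are equivalent, we may assume that they are equal and cancel them. The remaining left factor lies in $\mathscr F$, so the induction hypothesis applies.

Otherwise, Lemma 6.3 gives $\deg p_m\ne\deg q_k$. By symmetry, assume that $\deg q_k\ne2$. Proposition 6.4 turns the first factorization into one that ends with $q_k$, and we are in the previous case.

Finally, suppose that the two sequences of degrees agree. By Lemma 6.3, the last factors are equivalent. Cancelling them and repeating the argument shows that the factorizations coincide. ∎

Theorems 5.1 and 6.1 together prove the Main Theorem.

**Question 6.5.** Does Theorem 6.1 hold for every entire function? Does every solution of (1.1) reduce to one in which $u_2$ is $e^z$, $\cos z$, or one of the functions in part (2) of the Main Theorem?
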